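# Optimal regularity of optimal transport between convex hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gangbo and McCann showed that the optimal plan for the squared Euclidean distance between two convex hypersurfaces may split mass, and that it is carried by two continuous maps. For smooth, positively curved hypersurfaces and positive Hölder densities, we prove that both maps are bi-Lipschitz. No smallness is assumed, and the result is optimal even for smooth densities. We also show that the maps are $C^{1,\alpha}$ near almost every point at which mass splits. The main tool is an $\epsilon$-regularity theorem for plans with several sheets, which extends the variational approach of Otto, Prod'homme and Ried to costs without the twist condition.

## 1. Introduction

In this paper, we determine the optimal regularity in the transport problem with cost $|x-y|^2$ between two closed convex hypersurfaces of $\mathbb R^{n+1}$. Gangbo and McCann [GM] introduced this problem as a model for shape recognition. They proved that the optimal plan is unique but need not be induced by a map. It is carried by a homeomorphism and by a second continuous map, defined where mass splits.

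The problem is the basic example of transport without *twist*, that is, without injectivity of $y\mapsto\nabla_xc(x,y)$. On a closed manifold every smooth cost violates this condition, because $c(\cdot,y)-c(\cdot,y')$ has a critical point. There are results on uniqueness [AKM, MR] and rectifiability [MPW] in this generality. The regularity theory, however, assumes twist. This holds for full regularity [MTW, Loe, LTW] as well as for partial regularity [DF, OPR, CLLLW].

For the Gangbo–McCann problem, McCann and Sosio [MS] obtained Hölder estimates on round spheres, assuming only bounds on the densities. Kitagawa and Warren [KW] proved smoothness on spheres under closeness conditions that prevent splitting, and Jeong and Kitagawa [JK] gave conditions that prevent splitting on more general convex boundaries. To our knowledge, nothing beyond Hölder continuity was known once mass splits.

Our starting point is the variational approach of [GO, GHO], in the form given to it by Otto, Prod'homme and Ried [OPR]. Their idea is that on small scales a minimizer for a general cost almost minimizes a quadratic cost. Its displacement is then close to a harmonic gradient, and a Campanato iteration gives regularity. The idea has since been applied to regularized transport [GK, CKX]. We apply it to the individual sheets of a plan that splits mass, with the following differences:

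- In [OPR], the marginals are given. Here the marginals of a sheet are unknown, and only their sums are prescribed. We therefore treat all interacting sheets at once, as the edges of a graph.
- In [OPR], almost-minimality rests on subtracting from the cost its values on the diagonal. Here the subtractions must be compatible from sheet to sheet. This is possible if the graph is a tree, and $\epsilon$-regularity can fail otherwise.
- In [OPR], the competitor is built in Eulerian variables. Here we localize the comparison by means of the Kantorovich potentials, so that no boundary construction is needed.

Two further difficulties stand between $\epsilon$-regularity and a global result. The region where mass splits has a free boundary, across which the Jacobian may jump. Moreover, the mixed Hessian of the cost degenerates where the two normals are orthogonal. We show that the plan never reaches this degenerate set.

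### 1.1. Main results

Let $n\ge1$, and let $X,Y\subset\mathbb R^{n+1}$ be smooth boundaries of compact convex bodies, with positive definite second fundamental forms $\mathrm{II}$. We denote the outer unit normals by $N_x,N_y$ and set
$$\sigma(x,y):=N_x\cdot N_y .$$
Up to a factor, the mixed Hessian of the cost is the form $\xi\cdot\xi'$ on $N_x^\perp\times N_y^\perp$, whose determinant has modulus $|\sigma|$.

Fix $\alpha\in(0,1)$. Let $\mu,\nu$ be probability measures on $X,Y$ with positive densities $f,g\in C^{0,\alpha}$ with respect to surface measure $|\cdot|$. Let $\pi$ minimize $\int|x-y|^2\,d\pi$ among their couplings. Given $T:X\to Y$ with $\sigma(x,T(x))>0$, we write $T^-(x)$ for the other point at which the line $T(x)+\mathbb RN_x$ meets $Y$.

**Theorem 1.1.** *There are a bi-Lipschitz homeomorphism $T:X\to Y$, a compact (possibly empty) set $K\subset X$ and $\delta>0$ such that*
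$$\operatorname{Spt}\pi=\operatorname{graph}T\ \cup\ \operatorname{graph}T^-|_K,$$
*with $\sigma\ge\delta$ on the first graph and $\sigma\le-\delta$ on the second. The map $T^-$ is bi-Lipschitz on $K$, and the Kantorovich potentials are $C^{1,1}$ on $X$ and $Y$.*

Let $m$ be the density of the first marginal of $\pi\lfloor\{\sigma<0\}$, and let $K':=T^{-1}(T^-(K))$.

**Theorem 1.2.**

1. *The map $T$ is locally $C^{1,\alpha}$ on $X\setminus(K\cup K')$.*
2. *There is a set $O\subset K$, open in $X$, such that $m=0$ a.e. outside $O$. On $O$, the density $m$ is positive and locally $C^{0,\alpha}$, and $T,T^-$ are locally $C^{1,\alpha}$. The map $T$ is also locally $C^{1,\alpha}$ on $T^{-1}(T^-(O))$, and hence on a dense open subset of $X$.*
3. *If $f,g$ are smooth, the functions in 1 and 2 are smooth on the sets indicated. If moreover $n\le2$, then $T$ is smooth on all of $X\setminus(\partial K\cup\partial K')$.*

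Part 1 follows from Theorem 1.1 and the known theory. The new assertions concern $K$ and $K'$. The next result shows that "Lipschitz" cannot be replaced by "$C^1$", nor "dense" by "of full measure".

**Proposition 1.3.** *For every $X$ and $Y$ there are smooth positive $f,g$ such that the closure of the set where $T$ is not differentiable has positive measure.*

The theorems also apply to the Gromov–Wasserstein problem, see [Mem, DLV].

**Corollary 1.4.** *Let $X=Y=S^n$, and let $\pi$ minimize*
$$\iint\big(|x-x'|^2-|y-y'|^2\big)^2\,d\pi(x,y)\,d\pi(x',y')$$
*among couplings of $\mu$ and $\nu$. Then $M:=\int x\otimes y\,d\pi$ is invertible, and Theorems 1.1 and 1.2 apply to $(\mathrm{Id}\times M)_\#\pi$. In particular, $\operatorname{Spt}\pi$ consists of at most two disjoint bi-Lipschitz graphs.*

We do not study the regularity of $\partial K$. For $n\ge3$ we do not decide whether $T$ can be singular in the interior of $K$.

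### 1.2. Strategy of the proofs

We write $a\lesssim b$ for $a\le Cb$, with $C$ depending only on the data fixed in the argument, and $a\sim b$ for $a\lesssim b\lesssim a$. The Jacobian of $T$ is denoted by $JT$. The results quoted from the literature are stated in Appendix A.

#### 1.2.1. The contact set

By duality there are Lipschitz functions $u$ on $X$ and $v$ on $Y$, with $u(x)=\max_y(x\cdot y-v(y))$ and $v(y)=\max_x(x\cdot y-u(x))$, such that
$$D(x,y):=u(x)+v(y)-x\cdot y\ge0$$
vanishes on $\operatorname{Spt}\pi$. Let $\Gamma:=\{D=0\}$, and call $x,y$ *partners* if $(x,y)\in\Gamma$. The following description is essentially that of [GM].

**Lemma 1.5.** *The set $\Gamma\cap\{\sigma\ge0\}$ is the graph of a homeomorphism $T:X\to Y$. The function $u$ is $C^1$, and $\nabla u(x)$ is the tangential part of $T(x)$. If $(x,y)\in\Gamma$ and $\sigma(x,y)<0$, then*
$$T(x)=y+\lambda N_x,\qquad T^{-1}(y)=x+\lambda'N_y\qquad\text{with }\lambda,\lambda'>0,$$
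*and each of the points $T(x)$, $T^{-1}(y)$ has only one partner.*

Wherever mass splits, four points therefore interact along the path $T(x)-x-y-T^{-1}(y)$.

#### 1.2.2. $\epsilon$-regularity on trees

Consider a finite tree with at least one edge. Its vertices are divided into sources $I$ and targets $J$, and each edge $e=(i,j)$ joins $i\in I$ to $j\in J$. A *model* consists of positive definite symmetric $n\times n$ matrices $A_e$ and numbers $m_e>0$. We set
$$c_e^0(x,y):=\tfrac12A_e(y-x)\cdot(y-x),\qquad \rho_k^0:=\sum_{e\ni k}m_e,\qquad \mathbb A:=\sum_em_eA_e^{-1}.$$
A *configuration* consists of continuous functions $w_k,\rho_k$ on $B_8\subset\mathbb R^n$ for each vertex, and of a cost $c_e$ and a nonnegative measure $\pi_e$ on $B_8\times B_8$ for each edge, such that:

**(a)** $c_e(x,y)+w_i(x)-w_j(y)\ge0$, with equality on $\operatorname{Spt}\pi_e$;

**(b)** for each vertex $k$, the marginals at $k$ of the measures $\pi_e$, $e\ni k$, add up to $\rho_k\,dx$ on $B_4$.

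**Theorem 1.6.** *For every model and $\alpha\in(0,1)$ there is $\eta_0>0$ with the following property. Suppose that $0<\eta\le\eta_0$ and that a configuration satisfies*
$$\|c_e-c_e^0\|_{C^4}+\|\rho_k-\rho_k^0\|_{C^{0,\alpha}}+\|w_k\|_{C^0}\le\eta^4\quad\text{for all }e,k.\tag{1.1}$$
*Then $\|w_k\|_{C^{2,\alpha}(B_1)}\lesssim\eta$. Over $B_{1/2}$, each $\pi_e$ equals $(\mathrm{Id},T_e)_\#(\vartheta_e\,dx)$, where $T_e$ is a $C^{1,\alpha}$ diffeomorphism onto its image and $\vartheta_e\in C^{0,\alpha}$ is positive. If the $c_e$ and $\rho_k$ are smooth, so are $w_k,T_e,\vartheta_e$ on $B_{1/2}$.*

For a single edge this is a form of the theorem of [DF, OPR]. The proof occupies Sections 3–5.

**Remark 1.7.** The statement fails on a cycle of four edges. Let $\varphi$ be a small nonzero linear function. Take $c_e=\frac12|x-y|^2-\varphi(x)$ on two opposite edges and $c_e=\frac12|x-y|^2$ on the other two. Transport Lebesgue measure by the identity, along the first pair where $\varphi>0$ and along the second pair elsewhere. Then (a) and (b) hold with $w_i=\varphi_+$ and $w_j=0$.

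#### 1.2.3. The Lipschitz bound

Let $X_+:=\{x:\sigma(x,T(x))>0\}$, which is open.

**Proposition 1.8.** *The map $T$ is locally bi-Lipschitz on $X_+$.*

The proof follows the classical scheme for obstacle problems. We establish quadratic growth at points with two partners, and apply $\epsilon$-regularity at the scale of the distance to such points.

#### 1.2.4. Staying away from the degenerate set

**Proposition 1.9.** *The function $\sigma$ does not vanish on $\Gamma$.*

Here we double the variables, in the manner of [IL]. If the four points of a path are close together, curvature forces the product of the Jacobians $JT(x)$ and $JT^{-1}(y)$ to exceed one by a definite amount. Mass balance and continuity of the densities forbid this. Perturbing $D$ by a function of $\sigma$ extends the argument to $\sigma=0$.

## 2. The contact set

There is $\kappa>0$ such that $N_x\cdot(x-x')\ge\kappa|x-x'|^2$ on $X$, and likewise on $Y$. We shall often use the identity
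$$D(x',y)+D(x,y')=(x'-x)\cdot(y'-y)\qquad\text{for }(x,y),(x',y')\in\Gamma.\tag{2.1}$$

**Lemma 2.1.** *Suppose that $u(x')\ge u(x)+q\cdot(x'-x)$ for all $x'\in X$, and that $y=q+\lambda N_x\in Y$ with $\lambda\ge0$. Then $D(x,y)=0$, and $D(x',y)\ge\kappa\lambda|x'-x|^2$ for all $x'\in X$.*

*Proof.* We have $u(x')-x'\cdot y\ge u(x)-x\cdot y+\lambda N_x\cdot(x-x')$. Hence the maximum defining $v(y)$ is attained at $x$, and both claims follow. ∎

*Proof of Lemma 1.5.* Lemma 2.1 applies to every $q$ in the convex hull of the partners of $x$. Thus the last point of $Y$ on the line $q+\mathbb RN_x$ is a partner of $x$, and $\sigma\ge0$ there.

Suppose that $x$ has two partners with $\sigma\ge0$. Their projections onto $N_x^\perp$ differ. Let $q$ run through the middle third of the segment joining them. The resulting partners form a smooth arc in $Y$, on which $\lambda$ is bounded below. By Lemma 2.1 and (2.1), every point within distance $r$ of this arc has all its partners within distance $Cr$ of $x$. Comparing masses, as in [Loe], gives $r^{n-1}\lesssim r^n$, which is false for small $r$.

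By symmetry, the compact set $\Gamma\cap\{\sigma\ge0\}$ is a graph over both $X$ and $Y$. It is therefore the graph of a homeomorphism. All partners of $x$ have the same tangential part, which gives the claim on $u$. If $\sigma(x,y)<0$, the line $y+\mathbb RN_x$ enters the convex body at $y$. Hence $\lambda>0$, and Lemma 2.1 shows that $x$ is the only partner of $T(x)$. The claim on $T^{-1}(y)$ is symmetric. ∎

Define
$$E:=\{x:\ x\text{ has two partners}\},\qquad E':=\{x:\ T(x)\text{ has two partners}\}.$$
These are disjoint subsets of $X_+$. They are relatively closed in $X_+$, because $E=\{x\in X_+:D(x,T^-(x))=0\}$, and symmetrically for $E'$. For Borel sets $A\subset X$, mass balance gives
$$\nu(T(A))\le\mu(A)\ \text{ if }A\cap E'=\emptyset,\qquad \mu(A)\le\nu(T(A))\ \text{ if }A\cap E=\emptyset.\tag{2.2}$$

**Lemma 2.2.** *Let $x_0\in X_+$, and suppose that $\nu(T(A))=\mu(A)$ for all Borel sets $A$ near $x_0$. Then $T$ is a $C^{1,\alpha}$ diffeomorphism near $x_0$. It is smooth there if $f,g$ are.*

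*Proof.* Near $(x_0,T(x_0))$, the cost $-x\cdot y$ is nondegenerate and twisted in both variables. Its covariant Hessian in $x$ is $(y\cdot N_x)\mathrm{II}_x$. As a function of the tangential part of $y$, the height $y\cdot N_x$ is uniformly concave. So the strong Ma–Trudinger–Wang condition holds, as was already observed in [MTW].

A small coordinate ball $B$ around $T(x_0)$ is $c$-convex with respect to all nearby $x$. The map $T:T^{-1}(B)\to B$ is optimal because its graph lies in $\Gamma$. Now apply (A1) and Schauder theory. ∎

## 3. Almost-minimality with respect to the model costs

In Sections 3–5 we assume (1.1) with $\eta$ small. Constants depend on the model and on $\alpha$, and $o(\cdot)$ refers to $\eta\to0$.

By (a), $|x-y|\lesssim\eta^2$ on $\operatorname{Spt}\pi_e$. By (a) and (b), at every point of $B_4$ the function $w_i$ is touched from below by some $-c_e(\cdot,y)+\text{const}$. Thus the $w_i$ are semiconvex and the $w_j$ are semiconcave, with constants $\lesssim1$. Consequently
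$$|\nabla w_k|\lesssim\eta^2\quad\text{on }B_3.\tag{3.1}$$

Choose any vertex $0$ as root. For $z\in B_3$ and small $p\in\mathbb R^n$, put $(Z_0,p_0)=(z,p)$ and solve, edge by edge,
$$p_i=-\nabla_xc_e(Z_i,Z_j),\qquad p_j=\nabla_yc_e(Z_i,Z_j).\tag{3.2}$$
These are the relations underlying the chains of [MR]. For the model costs the solution is $p_k=p$ and $Z_k=z+S_kp$, where $S_0=0$ and $S_j-S_i=A_e^{-1}$. By the implicit function theorem, the actual solution differs from this one by $O(\eta^4)$ in $C^3$, as a function of $(z,p)$. Note that
$$\sum_{i\in I}\rho_i^0S_i-\sum_{j\in J}\rho_j^0S_j=-\mathbb A.\tag{3.3}$$

Fix $z_0\in B_1$. Let $P$ be a polynomial of degree at most two with $P(z_0)=0$ and
$$|P|:=|\nabla P(z_0)|+|\nabla^2P|\le2\sqrt\eta .$$
Inserting $p=\nabla P(z)$ gives charts $Z_k=\mathrm{Id}+o(1)$ in $C^2(B_3)$. Define functions $P_k$ by
$$P_0=P,\qquad P_j\circ Z_j=P_i\circ Z_i+c_e(Z_i,Z_j).\tag{3.4}$$
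There is no compatibility condition, since the graph has no cycles. Differentiating (3.4) shows inductively that $\nabla P_k\circ Z_k=p_k$.

We pass to the new variables
$$\hat w_k:=(w_k-P_k)\circ Z_k,\qquad \hat\rho_k:=(\rho_k\circ Z_k)\det\nabla Z_k,$$
$$\hat c_e(z,z'):=c_e(Z_i(z),Z_j(z'))+P_i(Z_i(z))-P_j(Z_j(z')),$$
and let $\hat\pi_e$ be the pull-back of $\pi_e$. Then (a) holds on $B_3\times B_3$, and (b) holds on $B_2$.

The cost $\hat c_e$ vanishes together with its gradient on the diagonal, and $\nabla^2\hat c_e=\nabla^2c_e^0+o(1)$. Writing $d:=z'-z$, we obtain
$$\hat c_e=\tfrac12A_ed\cdot d+o(|d|^2),\qquad -\nabla_z\hat c_e=A_ed+o(|d|),\qquad \nabla_{z'}\hat c_e=A_ed+o(|d|).\tag{3.5}$$
So replacing the costs by the model costs changes the energy of any plan by a small fraction of that energy. This is the form in which we use almost-minimality.

The failure of the charts to balance mass is measured by
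$$F_P:=\sum_{i\in I}\hat\rho_i-\sum_{j\in J}\hat\rho_j .$$
For the model data $F_P$ is constant, so in general
$$[F_P]_{C^{0,\alpha}(B_2)}\lesssim\eta^4.\tag{3.6}$$
For $r\in(0,1]$ we define the excess
$$\mathcal E(r,P):=\frac1r\sum_k\Big(\frac1{|B_r|}\int_{B_r(z_0)}|\nabla\hat w_k|^2\Big)^{1/2}+|F_P(z_0)|.$$

## 4. Harmonic approximation

Consider a sequence of configurations with $\eta\to0$, together with $z_0$, $r$, $P$ such that
$$|P|\le\sqrt\eta,\qquad \mathcal E(r,P)\le\varepsilon:=\eta r^\alpha.\tag{4.1}$$
We suppress the index of the sequence. Rescale $B_r(z_0)$ to $B_1$, dividing potentials and costs by $r^2$ and measures by $r^n$. This preserves (3.5) and the semiconvexity constants.

**Lemma 4.1.** *Along a subsequence, $F_P/\varepsilon$ converges uniformly on $B_1$ to a constant $h\in[-1,1]$. Moreover, there is a function $W$ with $\|\nabla W\|_{L^2(B_1)}\lesssim1$ such that*
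$$\varepsilon^{-1}\nabla\hat w_k\to\nabla W\ \text{ in }L^2_{\rm loc}(B_1)\text{ for every }k,\qquad \nabla\cdot\mathbb A\nabla W=h .$$

*Proof.* The first claim follows from (3.6) and (4.1).

**Step 1** (Masses of the sheets). By semiconvexity and (4.1), the subgradients of $\hat w_i$ and the supergradients of $\hat w_j$ tend to zero locally uniformly in $B_1$. By (a) and (3.5), $d\to0$ uniformly over those pairs in $\operatorname{Spt}\hat\pi_e$ that have one point in a given compact subset of $B_1$. The marginals of $\hat\pi_e$ have bounded densities, so $\hat\pi_e$-a.e. on $B_1\times B_1$,
$$\nabla\hat w_i(z)=A_ed+o(|d|),\qquad \nabla\hat w_j(z')=A_ed+o(|d|).\tag{4.2}$$
In particular, $\int_{B_1\times B_1}|d|^2\,d\hat\pi_e\lesssim\varepsilon^2$.

Along a subsequence, the two marginal densities of $\hat\pi_e$ have a common weak-$*$ limit in $L^\infty(B_1)$. At each vertex $k$ these limits add up to $\rho_k^0$. Removing the leaves of the tree one at a time shows that the limit on $e$ is the constant $m_e$.

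**Step 2** (A common weak limit). For $\zeta\in C_c^\infty(B_1)$, (a) and (3.5) give
$$\int\zeta(z)\big(\hat w_i(z)-\hat w_j(z')\big)\,d\hat\pi_e=O(\varepsilon^2).\tag{4.3}$$
Since $m_e>0$, Poincaré's inequality shows that the means of $\hat w_i$ and $\hat w_j$ differ by $O(\varepsilon)$. After subtracting one common constant, we may assume that each $\hat w_k/\varepsilon$ converges weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$. Dividing (4.3) by $\varepsilon$ and using Step 1, we see that all the limits coincide. Call this limit $W$.

**Step 3** (Comparison with a competitor). Define functions $\hat m_e$ by requiring $\sum_{e\ni k}\hat m_e=\hat\rho_k$ for all $k\ne0$. Then $\hat m_e\to m_e$ uniformly. For continuous $\varphi_k$ with compact support in $B_1$, property (b) reads
$$\sum_e\int\big(\varphi_i(z)-\varphi_j(z')\big)\,d\hat\pi_e=\sum_e\int\hat m_e(\varphi_i-\varphi_j)\,dz+\int F_P\,\varphi_0\,dz.\tag{4.4}$$
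Let $\Phi\in C^\infty(\overline{B_1})$, $\xi_e:=A_e^{-1}\nabla\Phi$ and $0\le\zeta\in C_c^\infty(B_1)$. We choose $\varphi_k=\zeta(\hat w_k-\varepsilon\Phi)$.

On $\operatorname{Spt}\hat\pi_e$ we have
$$\varphi_i(z)-\varphi_j(z')=\zeta(z)\big[\varepsilon(\Phi(z')-\Phi(z))-\hat c_e\big]+(\zeta(z)-\zeta(z'))(\hat w_j-\varepsilon\Phi)(z').$$
Use (3.5), complete the square in the first term, and apply Cauchy–Schwarz to the second. The left side of (4.4), divided by $\varepsilon^2$, is then at most
$$-G+\tfrac12\int\zeta\,\nabla\Phi\cdot\mathbb A\nabla\Phi+C_\zeta\|W-\Phi\|_{L^2}+o(1),$$
where
$$G:=\frac1{2\varepsilon^2}\sum_e\int\zeta(z)\,A_e\big(d-\varepsilon\xi_e(z)\big)\cdot\big(d-\varepsilon\xi_e(z)\big)\,d\hat\pi_e .$$

For the right side we apply (a) along the competitor $z\mapsto z+\varepsilon\xi_e(z)$:
$$\hat w_i(z)-\hat w_j(z)\ge\hat w_j(z+\varepsilon\xi_e)-\hat w_j(z)-\tfrac12\varepsilon^2\nabla\Phi\cdot\xi_e-o(\varepsilon^2).$$
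The quotient $\varepsilon^{-2}(\hat w_j(z+\varepsilon\xi_e)-\hat w_j(z))$ converges weakly in $L^2_{\rm loc}$ to $\nabla W\cdot\xi_e$. Since $\hat m_e>0$, the right side of (4.4), divided by $\varepsilon^2$, is at least
$$\int\zeta\,\big(\nabla W-\tfrac12\nabla\Phi\big)\cdot\mathbb A\nabla\Phi-C_\zeta\|W-\Phi\|_{L^2}-o(1).$$
Therefore
$$\limsup G\le\int\zeta\,(\nabla\Phi-\nabla W)\cdot\mathbb A\nabla\Phi+C_\zeta\|W-\Phi\|_{L^2}.$$
Let $\Phi\to W$ in $H^1(B_1)$. By (4.2) and (b), we obtain the asserted strong convergence.

**Step 4** (The equation). Take all $\varphi_k$ equal to one $\varphi\in C_c^\infty(B_1)$ in (4.4), and divide by $\varepsilon$. By (4.2) and Steps 1 and 3, the limit is $-\int\nabla\varphi\cdot\mathbb A\nabla W=h\int\varphi$. ∎

## 5. One-step improvement and proof of $\epsilon$-regularity

**Lemma 5.1.** *There are $\theta\in(0,\frac18)$ and $C_0$ such that the following holds for small $\eta$. If (4.1) is satisfied, there is a polynomial $Q$ of degree at most two with $Q(z_0)=0$ and*
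$$r^{-1}|\nabla Q(z_0)|+|\nabla^2Q|\le C_0\eta r^\alpha,\qquad \mathcal E(\theta r,P+Q)\le\eta(\theta r)^\alpha .$$

*Proof.* It suffices to find $Q$ along a subsequence of any sequence as in Section 4, with $\theta$ and $C_0$ independent of the sequence. By Lemma 4.1 and interior estimates, the first three derivatives of $W$ are $\lesssim1$ on $B_{1/2}$. Let $q$ be the second-order Taylor polynomial of $W-W(0)$ at $0$, and set
$$Q(z):=\varepsilon r^2q\big((z-z_0)/r\big).$$
This fixes $C_0$. We now work in the unscaled variables.

**Step 1** (Change of the potentials). Let $Z_k^t,P_k^t$ be the objects of Section 3 for $P+tQ$, $t\in[0,1]$. On $B_r(z_0)$ we have $|Z_k^t-Z_k|\lesssim\varepsilon r$ and $\nabla Z_k^t=\mathbb I+o(1)$. Differentiating (3.4) in $t$ and using (3.2), we find
$$(\partial_tP_j^t)\circ Z_j^t=(\partial_tP_i^t)\circ Z_i^t .$$
At the root this function equals $Q$, so it does at every vertex. Hence
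$$(P_k^1-P_k)\circ Z_k=\int_0^1Q\circ(Z_k^t)^{-1}\circ Z_k\,dt .$$
On $B_{r/2}(z_0)$, the gradient of the right side is $\nabla Q+o(\varepsilon r)$. Moreover, for fixed $\theta$ we eventually have $Z_k^1(B_{\theta r}(z_0))\subset Z_k(B_{2\theta r}(z_0))$. Since $|\nabla W-\nabla q|\lesssim\theta^2$ on $B_{2\theta}$, Lemma 4.1 bounds the first term of $\mathcal E(\theta r,P+Q)$ by $C\theta\varepsilon+o(\varepsilon)$.

**Step 2** (Change of the mass balance). At $z_0$ we have $\nabla Z_k^1-\nabla Z_k=S_k\nabla^2Q+o(\varepsilon)$, and
$$\rho_k(Z_k^1)-\rho_k(Z_k)=O(\eta^4r^\alpha)=o(\varepsilon).$$
By (3.3) and the equation for $W$,
$$F_{P+Q}(z_0)=\varepsilon\big(h-\operatorname{tr}(\mathbb A\nabla^2W(0))\big)+o(\varepsilon)=o(\varepsilon).$$
It remains to choose $\theta$ with $C\theta<\theta^\alpha$. ∎

*Proof of Theorem 1.6.* By (1.1) and (3.1), $\mathcal E(1,0)\lesssim\eta^2$ for every $z_0\in B_1$. We iterate Lemma 5.1, starting from $P=0$. The increments add up to $O(\eta)$, so the condition $|P|\le\sqrt\eta$ persists. At the root, $\hat w_0=w_0-P$. Thus for every $z_0\in B_1$ and $r=\theta^l$ there is a polynomial $P$ of degree at most two with
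$$\frac1{|B_r|}\int_{B_r(z_0)}|\nabla w_0-\nabla P|^2\le\eta^2r^{2+2\alpha}.$$
Campanato's criterion gives $\|w_0\|_{C^{2,\alpha}(B_1)}\lesssim\eta$. The root was arbitrary, so this holds at every vertex.

On $\operatorname{Spt}\pi_e$ we have $\nabla w_i(x)=-\nabla_xc_e(x,y)$. For $x\in B_{3/4}$ this means $y=T_e(x)$, where $T_e=\mathrm{Id}+O(\eta)$ in $C^{1,\alpha}$. We now solve (b), starting from the leaves. On $B_{2/3}$, this expresses $\vartheta_e$ as a signed sum of pull-backs of the densities $\rho_k$ by compositions of the maps $T_{e'}^{\pm1}$. Hence $\vartheta_e=m_e+O(\eta)$ in $C^{0,\alpha}$.

In particular, all sheets carry mass everywhere in this region. The points obtained from (3.2) with $p=\nabla w_0(z)$ are therefore the successive images of $z$, and mass balance becomes $F_{w_0}=0$. This is a second-order equation for $w_0$. By (3.3), its linearization has principal part close to $-\operatorname{tr}(\mathbb A\nabla^2)$. For smooth data, Schauder theory gives smoothness. ∎

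## 6. The Lipschitz bound

*Proof of Proposition 1.8.* Outside $E\cup E'$, the claim follows from (2.2) and Lemma 2.2. By symmetry, it suffices to work in a small neighbourhood $\mathcal U\Subset X_+\setminus E'$ of a point $x_*\in E$. We shrink $\mathcal U$ when necessary.

**Step 1** (Lower bounds). The length $|T(x)-T^-(x)|$ is bounded below on $\mathcal U$. Lemma 2.1 and (2.1) give
$$D(x',T(x))\gtrsim|x'-x|^2,\qquad |T(x')-T(x)|\gtrsim|x'-x|,\qquad D(x,y)\lesssim|y-T(x)|^2\tag{6.1}$$
for $x\in E\cap\mathcal U$, $x'\in X$ and $y\in Y$. Use the second bound on $E$, the equality in (2.2) off $E$, and the first inequality in (2.2) everywhere. We obtain
$$|T(A)|\sim|A|\qquad\text{for all Borel sets }A\subset\mathcal U.\tag{6.2}$$

**Step 2** (Rescaling). Let $x_l\in E$ lie in a compact subset of $\mathcal U$, and let $r_l\to0$. Project $X$ near $x_l$, and $Y$ near $y_l:=T(x_l)$, onto the same space $N_{x_l}^\perp\cong\mathbb R^n$. These are uniformly smooth charts, because $\sigma(x_l,y_l)$ is bounded below. Centre them at $x_l$ and $y_l$, dilate by $1/r_l$, and call the coordinates $\xi$ and $p$.

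Put $u_l(\xi):=r_l^{-2}D(x,y_l)$ and $v_l(p):=r_l^{-2}D(x_l,y)$, and let $T_l$ be the rescaled map. Since $(x-x_l)\cdot N_{x_l}$ vanishes to second order,
$$r_l^{-2}D=u_l(\xi)+v_l(p)-\xi\cdot p+R_l(\xi,p),\qquad R_l\to0\text{ in }C^\infty_{\rm loc}.\tag{6.3}$$

**Step 3** (Upper bounds on $E$). By (6.1), $0\le v_l\lesssim|p|^2$ and $|T_l^{-1}(p)|\lesssim|p|$. By (6.3), a subsequence of $v_l$ converges locally uniformly to a convex function $V$. Every limit of $T_l^{-1}(p_l)$ with $p_l\to p$ belongs to $\partial V(p)$. So (6.2) implies $|\partial V(A)|\gtrsim|A|$ for compact $A$.

Suppose that an ellipsoid $L$ lies in $\{V\le h\}$. On the concentric ellipsoid of half the size, the subgradients of $V$ lie in a set of measure $\lesssim h^n/|L|$. Hence $|L|\lesssim h^{n/2}$. The convex set $\{V\le h\}$ also contains a ball of radius $\gtrsim\sqrt h$ around $0$, so its diameter is $\lesssim\sqrt h$. Thus $V\gtrsim|p|^2$.

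The sequences $x_l,r_l$ were arbitrary. Arguing by contradiction, we conclude that $D(x,y)\gtrsim|y-T(x)|^2$ for $x\in E$ near $x_*$ and $y$ near $T(x_*)$. With (2.1) and (6.1),
$$|T(x')-T(x)|\sim|x'-x|,\qquad D(x',T(x))\sim|x'-x|^2\qquad(x\in E\cap\mathcal U,\ x'\in\mathcal U).\tag{6.4}$$

**Step 4** (Upper bounds off $E$). Suppose that $x_l'\notin E$, $x_l'\to x_*$ and $|\nabla T(x_l')|\to\infty$. Let $x_l$ be a point of $E$ closest to $x_l'$, and rescale with $r_l=|x_l-x_l'|$. We may assume that the coordinates of $x_l'$ converge to a unit vector $\xi_*$.

By (6.3) and (6.4), along a subsequence $u_l$ and $v_l$ converge to conjugate convex functions $U$ and $V$, with $U\sim|\xi|^2$. The rescalings of $(T^{-1},\mathrm{Id})_\#\nu$ converge to a measure on the graph of $\partial U$. Its second marginal is a constant multiple of Lebesgue measure. Its first marginal is comparable to Lebesgue measure by (6.2), and has constant density on $B_{1/2}(\xi_*)$ by (2.2). The Monge–Ampère measure of $U$ is a multiple of this first marginal. By (A2), $U$ is smooth near $\xi_*$, with $A:=\nabla^2U(\xi_*)>0$, and $T_l\to\nabla U$ locally uniformly.

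Introduce coordinates $\xi=\xi_*+sz$ and $p=\nabla U(\xi_*)+sAz'$, and divide (6.3) by $s^2$. Move the second-order Taylor polynomials of $U$ and $V$ from the potentials into the cost. For a small fixed $s$ and all large $l$, the rescaled plan $\pi$ then gives a configuration with one edge that satisfies (1.1), with $A_e=A$. Theorem 1.6 bounds $\nabla T(x_l')$, a contradiction.

Thus $\limsup_{x'\to x}|T(x')-T(x)|/|x'-x|$ is bounded uniformly over all $x$ near $x_*$, and $T$ is Lipschitz there. The same quantity for $T^{-1}$ is bounded on $T(E)$ by (6.4). Off $T(E)$, it is bounded by (6.2) and the bound on $\nabla T$. ∎

We record a consequence. For a.e. $x\in X_+$, let $H(x)\ge0$ be the Hessian of $D(\cdot,T(x))$ at $x$. For a.e. $y\in T(X_+)$, let $H'(y)\ge0$ be the Hessian of $D(T^{-1}(y),\cdot)$ at $y$. Differentiating $\nabla D(x,T(x))=0$ gives
$$\det H(x)=\sigma(x,T(x))\,JT(x),\qquad \det H'(y)=\sigma(T^{-1}(y),y)\,JT^{-1}(y).\tag{6.5}$$

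## 7. Staying away from the degenerate set: Proof of Theorem 1.1

For $r\ge0$, consider the convex function $\phi_r(s):=r(r-s)_+^2-r^3$. Note that $\phi_0=0$.

**Lemma 7.1.** *Fix $C_1$. There is no sequence of triples $(x,y,r)$, with $r\ge0$, $s:=\sigma(x,y)\le0$ and $0<t:=r+|s|\to0$, such that $D-\phi_r\circ\sigma$ has a local minimum at $(x,y)$ and*
$$D(x',y')-D(x,y)\ge\phi_r'(s)\big(\sigma(x',y')-s\big)-C_1t^2\big(|x'-x|^2+|y'-y|^2\big)\tag{7.1}$$
*for all $(x',y')\in X\times Y$.*

*Proof.* Suppose that there is such a sequence. Define unit tangent vectors at $x$ and $y$ by
$$e:=\frac{N_y-sN_x}{\sqrt{1-s^2}},\qquad e':=\frac{N_x-sN_y}{\sqrt{1-s^2}},$$
so that $e\cdot e'=|s|$. Put
$$a:=\mathrm{II}_x(e,e),\qquad b:=\mathrm{II}_y(e',e'),\qquad \tau:=-\phi_r'(s)=2rt,$$
$$\ell:=\nabla_x\sigma=\sqrt{1-s^2}\,\mathrm{II}_xe,\qquad \ell':=\nabla_y\sigma=\sqrt{1-s^2}\,\mathrm{II}_ye' .$$

**Step 1** (The partners of $x$ and $y$). Taking $y'=y$ in (7.1) gives
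$$u(x')-u(x)\ge(y-\tau\ell)\cdot(x'-x)-Ct^2|x'-x|^2\ge q\cdot(x'-x),$$
where $q:=y-\tau\ell+C\kappa^{-1}t^2N_x$. For $\lambda=O(t)$, the signed distance from $y^+:=y-\tau\ell+\lambda N_x$ to $Y$ is
$$\tfrac12b\lambda^2-|s|\lambda-2art+O(t^3).$$
Hence $y^+\in Y$ for some $\lambda\sim t$ with $b\lambda\ge2|s|-O(t^2)$. For this value,
$$0<\sigma(x,y^+)=b\lambda-|s|+O(t^2).$$
By Lemma 2.1, $y^+=T(x)$, and $x$ is its only partner. In particular, $x\in X_+\setminus E'$.

Symmetrically, $x^+:=T^{-1}(y)=x-\tau\ell'+\lambda'N_y$ with $\lambda'\sim t$. We have $x^+\in X_+\setminus E$ and $\sigma(x^+,y)=a\lambda'-|s|+O(t^2)$.

**Step 2** (Upper bound from mass balance). By Proposition 1.8, $u$ is $C^{1,1}$ near $x$ and $v$ is $C^{1,1}$ near $y$. By (2.2), $JT\le f/(g\circ T)$ a.e. near $x$, and $JT^{-1}\le g/(f\circ T^{-1})$ a.e. near $y$.

Using (A3), approach $(x,y)$ by points where these inequalities and (6.5) hold, and along which the Hessian of $D-\phi_r\circ\sigma$ has a nonnegative limit. Let $H,H'$ be limits of the forms in (6.5) along these points. The densities are uniformly continuous and positive, so $f(x)g(y)/(f(x^+)g(y^+))\to1$. Therefore
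$$\sqrt{\det H\det H'}\le\sqrt{ab\lambda\lambda'}+o(t).\tag{7.2}$$

**Step 3** (Lower bound from curvature). The function $D(\cdot,y)-D(\cdot,y^+)$ is the restriction to $X$ of an affine function with gradient $y^+-y$. Its covariant Hessian at $x$ is $-\lambda\mathrm{II}_x$. The same holds on $Y$ with $\lambda'$. The Hessian of $\phi_r\circ\sigma$ is
$$2r(\ell\cdot\xi+\ell'\cdot\xi')^2+O(t^2)(|\xi|^2+|\xi'|^2).$$
Thus, for tangent vectors $\xi$ at $x$ and $\xi'$ at $y$,
$$H(\xi,\xi)+H'(\xi',\xi')\ge2\xi\cdot\xi'+2r(\ell\cdot\xi+\ell'\cdot\xi')^2+(1-o(1))\big(\lambda\mathrm{II}_x(\xi,\xi)+\lambda'\mathrm{II}_y(\xi',\xi')\big).$$
By Cauchy–Schwarz, $\mathrm{II}_x(\xi,\xi)\ge(\ell\cdot\xi)^2/a$ and $\mathrm{II}_y(\xi',\xi')\ge(\ell'\cdot\xi')^2/b$. So the right side is at least $2\mathcal B(\xi,\xi')$, where
$$\mathcal B(\xi,\xi'):=\xi\cdot\xi'+k(\ell\cdot\xi)(\ell'\cdot\xi'),\qquad k:=4r+(1-o(1))\sqrt{\lambda\lambda'/(ab)} .$$
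This inequality means that $\mathcal B=H^{1/2}ZH'^{1/2}$ for a contraction $Z$. Hence $\det H\det H'\ge(\det\mathcal B)^2$.

Complete an orthonormal basis of $N_x^\perp\cap N_y^\perp$ by $e$ and by $e'$, respectively. In these two bases, $\xi\cdot\xi'$ has matrix $\operatorname{diag}(1,\dots,1,|s|)$. Therefore $\det\mathcal B=|s|+kab+O(t^2)$, and
$$\sqrt{\det H\det H'}\ge\sqrt{ab\lambda\lambda'}+|s|+4abr-o(t).$$
Since $|s|+4abr\gtrsim t$, this contradicts (7.2). ∎

*Proof of Proposition 1.9.* Every point of $\Gamma$ is a minimum of $D$ and satisfies (7.1) with $r=0$. By Lemma 7.1, there is $\delta_1>0$ such that
$$\Gamma\cap\{-\delta_1\le\sigma<0\}=\emptyset.\tag{7.3}$$
Suppose that $\sigma$ vanishes somewhere on $\Gamma$. For $r>0$, let $(x,y)$ minimize $D-\phi_r\circ\sigma$ on $\{\sigma\ge-\delta_1\}$, and put $s=\sigma(x,y)$. The minimum is nonpositive, so $0\le D(x,y)\le\phi_r(s)$. It follows that $s\le0$, and that $D(x,y)\to0$ as $r\to0$. By (7.3), $s\to0$. In particular, $(x,y)$ is a local minimum on $X\times Y$ for small $r$.

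If $\sigma(x',y')\ge-\delta_1$, then (7.1) follows from minimality and the convexity of $\phi_r$. Otherwise $|x'-x|+|y'-y|\gtrsim\delta_1$, and (7.1) follows from $D\ge0$, $D(x,y)\le t^3$ and $|\phi_r'(s)|\le2t^2$. This contradicts Lemma 7.1. ∎

*Proof of Theorem 1.1.* By compactness, $|\sigma|\ge\delta>0$ on $\Gamma$. So $X_+=X$, and $T$ is bi-Lipschitz by Proposition 1.8. Lemma 1.5 then gives $u,v\in C^{1,1}$.

The point $T^-(x)$ is a smooth function of $(x,T(x))$, so $T^-$ is Lipschitz. Its inverse on $T^-(E)$ is the analogous map built from $T^{-1}$, and is Lipschitz as well. Let $K\subset E$ be the projection of the compact set $\operatorname{Spt}\pi\cap\{\sigma<0\}$.

Finally, the first marginal of $\pi\lfloor\{\sigma>0\}$ has density $f$ off $E$ and $(g\circ T)JT$ on $E$. Both are bounded below, so the whole graph of $T$ lies in $\operatorname{Spt}\pi$. ∎

## 8. Partial regularity: Proofs of Theorem 1.2 and Corollary 1.4

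*Proof of Theorem 1.2.* Part 1 and its smooth version follow from Lemma 2.2.

**Step 1** (Blow-up where mass splits). For $x_0\in K$, write $y_0=T(x_0)$, $y_1=T^-(x_0)$ and $x_1=T^{-1}(y_1)$. Bi-Lipschitz maps preserve null sets. Hence a.e. $x_0$ with $m(x_0)>0$ has the following properties:

- it is a density point of $K$ and a Lebesgue point of $m$;
- $T$ and $T^-$ are differentiable at $x_0$, and $T$ is differentiable at $x_1$.

At such a point, $u$ and $v$ have second-order expansions at all four vertices of the path $y_0-x_0-y_1-x_1$.

On each of the three edges, the Hessian of $D$ is a nonnegative quadratic form with invertible mixed part. It vanishes on the graph of the derivative $L_e$ of the corresponding map, and $L_e$ is invertible. It is therefore a positive definite form in $\xi'-L_e\xi$.

Choose charts at the four vertices in which all three $L_e$ are the identity. Move the second-order Taylor polynomials of $u$ and $v$ into the cost $-x\cdot y$. Take the remainders of $u$ as the $w_i$, and the remainders of $-v$ as the $w_j$. Now dilate by $1/r$, with the normalizations of Section 4, and let $r\to0$. The costs converge in $C^4$ to model costs, the $w_k$ converge uniformly to zero, and the densities converge in $C^{0,\alpha}$ to positive constants $\rho_k^0$.

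By Lemma 1.5, the four vertices have no further partners. Since $\Gamma$ is closed and the rescaled displacements tend to zero, (b) holds for small $r$. On each outer edge, the limiting density $m_e$ is the constant $\rho_k^0$ of its leaf. On the middle edge it is a positive multiple of $m(x_0)$. Passing to the limit in (b) gives $\rho_k^0=\sum_{e\ni k}m_e$.

Theorem 1.6 thus applies for small $r$. Let $O$ be the union of the resulting neighbourhoods of the points $x_0$. It carries all of $m$, so it is dense in $K$. The open set $T^{-1}(T^-(O))$ is then dense in $K'$. This proves part 2 and its smooth version.

**Step 2** (The case $n\le2$). Let $f,g$ be smooth. For $x\in\operatorname{int}K$, the points $y_0,y_1,x_1$ and the lengths $\lambda,\lambda'$ of Lemma 1.5 are smooth functions of $(x,\nabla u(x))$. Let
$$G:=\nabla^2u+(y_1\cdot N_x)\mathrm{II}_x$$
be the Hessian of $D(\cdot,y_1)$ at $x$. Let $\mathcal C$ be the matrix of $\xi\cdot\xi'$ at $(x,y_1)$ in local orthonormal frames.

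Differentiating $\nabla D(x,T^-(x))=0$ shows that, a.e., $G=\mathcal C\nabla T^-$ and the Hessian of $D(x,\cdot)$ at $y_1$ is $\mathcal C^{\mathsf T}G^{-1}\mathcal C$. In particular, $G$ stays in a compact convex set of positive definite matrices. Moreover,
$$H(x)=G+\lambda\mathrm{II}_x,\qquad H'(y_1)=\mathcal C^{\mathsf T}G^{-1}\mathcal C+\lambda'\mathrm{II}_{y_1}.$$
By (6.5), mass balance at $x$ and at $y_1$ takes the form
$$f-a_0\det(G+B)=m=\det G\,\big(a_1-a_2\det(G^{-1}+B')\big).\tag{8.1}$$
Here the numbers $a_i>0$ and the matrices $B,B'>0$ are smooth functions of $(x,\nabla u)$.

Since $m\ge0$, we may replace the last bracket by its positive part. The right side is then nondecreasing in $G$, and the left side is strictly decreasing. So (8.1) is uniformly elliptic on the convex set above, with Lipschitz dependence on $x$. Inf-convolution with a Pucci operator extends it to a uniformly elliptic operator on all symmetric matrices.

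By (A4), $u$ is locally $C^{2,\beta}$ in $\operatorname{int}K$. Equation (8.1) itself is smooth and elliptic along this solution, so Schauder theory gives smoothness. Finally, $x\mapsto x_1$ is a smooth bi-Lipschitz map from $\operatorname{int}K$ onto $\operatorname{int}K'$, and $T(x_1)=T^-(x)$. Hence $T$ is also smooth on $\operatorname{int}K'$. ∎

*Proof of Corollary 1.4.* On the sphere, the functional equals a constant minus $8|M|^2$, where $|M|$ is the Frobenius norm. So $\pi$ maximizes $|M|^2$. By Cauchy–Schwarz, it also maximizes $\pi'\mapsto\int x\cdot My\,d\pi'$. This linearization is standard, see [DLV]. If $M$ is invertible, $(\mathrm{Id}\times M)_\#\pi$ is therefore optimal between $S^n$ and the ellipsoid $MS^n$.

Suppose that $M^{\mathsf T}a=Mb=0$ for unit vectors $a,b$. Let $\bar x,\bar y$ be the projections of $x,y$ onto $a^\perp,b^\perp$, so that $M=\int\bar x\otimes\bar y\,d\pi$. Almost surely, the conditional laws of $\mu$ given $\bar x$ and of $\nu$ given $\bar y$ have two atoms each.

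Keep the joint law of $(\bar x,\bar y)$, and couple these conditional laws either independently or monotonically. We obtain two admissible plans with the same value of $\int\bar x\otimes\bar y$ and different values of $\int(a\cdot x)(b\cdot y)$. One of the latter values is nonzero, and that plan has a larger $|M|$. This is a contradiction. ∎

## 9. Sharpness: Proof of Proposition 1.3

In this section we ignore the normalization of the total mass.

**Step 1** (Contact without mass). Choose $(x,y)$ with $\sigma(x,y)<0$. Choose smooth positive densities having more than half of their mass in small neighbourhoods of $x$ and of $y$, respectively. Then $m\not\equiv0$, so $O\ne\emptyset$.

Multiply $\pi\lfloor\{\sigma<0\}$ by $1-\chi(x)$, where $\chi\in C_c^\infty(O;[0,1])$ equals $1$ on a small coordinate ball $O_1$. The new plan is still supported in $\Gamma$, and has smooth positive marginals. We call these $f,g$ again. Now the graph of $T^-|_{O_1}$ lies in $\Gamma$ but carries no mass. By Lemma 2.1 we can take $O_1$ so small that, for all $y\in T(O_1)$, the function $D(\cdot,y)$ is uniformly convex in a fixed, larger coordinate ball.

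**Step 2** (Creating one free boundary). Let $B\Subset B'\Subset O_1$ be concentric coordinate balls, and let $\varepsilon>0$ be small. For a function $w$ supported in $B'$, let $T_w(x)$ be the point near $T(x)$ whose tangential part is $\nabla(u+w)(x)$. We construct $w\ge0$ such that:

- $w$ vanishes on $B$, has compact support in $B'$, and is smooth up to $\partial B$ from outside;
- $w=0$ and $\nabla w=0$ on $\partial B$;
- $(g\circ T_w)JT_w-f-\varepsilon$ vanishes to infinite order on $\partial B$ from outside.

We have $(g\circ T)JT=f$ on $O_1$. By (6.5), the last condition is a formal noncharacteristic Cauchy problem. It determines the second normal derivative of $w$ as a positive multiple of $\varepsilon$. It then determines all higher normal derivatives successively, as smooth functions of $\varepsilon$ and the boundary point that vanish at $\varepsilon=0$.

Borel's lemma, with $\varepsilon$ as a parameter, realizes these derivatives by a function $\varepsilon\tilde w$ with $\tilde w$ jointly smooth. It is positive in a fixed outer collar of $\partial B$, where we cut it off. Thus $w\to0$ in $C^\infty(\overline{B'}\setminus B)$ as $\varepsilon\to0$.

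Now change the plan in three ways.

1. Add the measure $\varepsilon(\mathrm{Id},T^-)_\#(dx\lfloor B)$.
2. Over $T(B')$, replace the plan by $(T_w^{-1},\mathrm{Id})_\#\nu$. Replace $u$ by $u+w$, and redefine $v$ on $T(B')$ so that $D$ vanishes on the graph of $T_w$.
3. Carry out the symmetric construction on $T^-(B')$. This adds a nonnegative function to $v$ there, which vanishes on $T^-(B)$, and redefines $u$ on $T^{-1}(T^-(B'))$. The constant $\varepsilon$ is replaced by the smooth density of $T^-_\#(\varepsilon\,dx)$.

On $B'$, the new first marginal has density $f+\varepsilon$ in $B$ and $(g\circ T_w)JT_w$ outside. It is smooth and positive. The same holds for the second marginal on $T^-(B')$, and the marginals are unchanged elsewhere.

The new function $D$ vanishes on the new plan. We check that $D\ge0$. It has not decreased unless $y\in T(B')$ or $x\in T^{-1}(T^-(B'))$. Let $y\in T(B')$. On the larger ball of Step 1, the new $D(\cdot,y)$ is still convex, and it has a critical point with value zero. Outside that ball, the old $D(\cdot,y)$ was bounded below by a positive constant, and the perturbation is small. The other case is symmetric.

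The new plan is therefore optimal. Its homeomorphism equals $T_w$ on $B'$, and is not differentiable at any point of $\partial B$.

**Step 3** (Accumulation). Let $Z\subset O_1$ be compact and nowhere dense, with $|Z|>0$. Choose balls $B_l'\Subset O_1\setminus Z$ with disjoint closures and radii tending to zero, whose accumulation set is $Z$. Perform Step 2 in all of them. Choose $\varepsilon_l$ so small that the $l$-th perturbations of $f$ and $g$ have $C^l$ norm at most $2^{-l}$, and that the perturbations of the potentials are uniformly small in $C^{1,1}$. The resulting densities are smooth and positive, and the verification of optimality is unchanged. The points where $T$ is not differentiable accumulate at every point of $Z$. ∎

## Appendix A. Quoted results

Besides Kantorovich duality, Campanato's criterion and linear elliptic theory, we have used the following.

**(A1)** [LTW]. Let $\Omega,\Omega^*\subset\mathbb R^n$ be bounded domains. Let $c$ be smooth, nondegenerate and twisted in both variables on $\overline\Omega\times\overline{\Omega^*}$, and let it satisfy the strong Ma–Trudinger–Wang condition. Suppose that $\Omega^*$ is $c$-convex with respect to $\Omega$, and that the densities are $C^{0,\alpha}$ and bounded away from $0$ and $\infty$. Then the potential belongs to $C^{2,\alpha}_{\rm loc}(\Omega)$.

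**(A2)** (Caffarelli, Pogorelov; see [Caf, Fig]). Let $U:\mathbb R^n\to\mathbb R$ be convex and superlinear, with Monge–Ampère measure between two positive multiples of Lebesgue measure. Then $U$ is strictly convex and $C^1$. It is smooth, with positive definite Hessian, on every open set where this measure has constant density.

**(A3)** (Bony, Jensen; see [CIL, Appendix]). A local minimum point of a $C^{1,1}$ function can be approached, outside any prescribed null set, by points of twice differentiability whose Hessians converge to a nonnegative matrix.

**(A4)** ([Nir] together with [CC, Chapter 8]; elementary for $n=1$). Let $n\le2$, and let $F(M,x)$ be uniformly elliptic in $M$ and Lipschitz in $x$, uniformly in $M$. Then every $C^{1,1}$ function satisfying $F(\nabla^2u,x)=0$ a.e. is locally $C^{2,\beta}$ for some $\beta>0$.
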